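\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Realization of noncommutative Choquet simplices]{Realization of noncommutative Choquet simplices and property (T)}
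\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every second countable locally compact group, we determine which metrizable compact nc convex sets arise as the invariant nc states of an action on a unital C*-algebra. If the group has Kazhdan's property (T), they are the nc Bauer simplices. Otherwise, they are all of the nc simplices. For non-compact groups the C*-algebra can be taken to be simple. This completes the characterization of property (T) due to Kennedy and Shamovich.

We also solve the corresponding problem for classical simplices. In particular, a countably infinite group fails to have property (T) if and only if every metrizable Choquet simplex is the set of invariant measures of a free minimal action of the group on the Cantor set. This extends a theorem of Downarowicz from the integers to the largest possible class of countable groups.
\end{abstract}

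\subjclass[2020]{Primary 46A55, 46L55, 37B05; Secondary 22D55, 46L07}
\keywords{noncommutative Choquet simplex, invariant state, unique ergodicity, minimal Cantor action, Kazhdan's property (T)}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When a group acts on a compact space, the invariant probability measures, if there are any, form a Choquet simplex. A basic problem is to decide which simplices a given group can produce. For the integers there is no restriction: Downarowicz \cite{Dow} realized every metrizable simplex by a minimal Toeplitz subshift. His theorem was extended to infinite residually finite amenable groups by Cortez and Petite \cite{CP}, and free minimal Cantor realizations were obtained for congruent monotileable amenable groups by Cecchi and Cortez \cite{CC}.

For other groups there is an obstruction. Glasner and Weiss \cite{GW} showed that a group with Kazhdan's property (T) produces only Bauer simplices, whereas the Bernoulli shift over a countable group without property (T) produces the Poulsen simplex. Recent results in this direction, for permutation groups and for traces, can be found in \cite{Iba,Slu}.

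For an action on a noncommutative C*-algebra, the appropriate object is the set of invariant nc states, which is a compact nc convex set in the sense of Davidson and Kennedy \cite{DK}. Kennedy and Shamovich \cite{KS} introduced nc simplices and proved that the invariant nc states for a discrete group always form one. They also proved that the group has property (T) precisely when this nc simplex is always an nc Bauer simplex, that is, the nc state space of a C*-algebra. Kennedy, Kim and Manor \cite{KKM} extended both results to second countable locally compact groups.

These theorems give necessary conditions for a compact nc convex set to be a set of invariant nc states. In this paper we will show that, in the metrizable setting, the conditions are sufficient for every group. As far as we know, this is new even for the integers.

\begin{thm}\label{thm:main-nc}
Let $G$ be a second countable locally compact group and let $L$ be a metrizable compact nc convex set. Say that $G$ realizes $L$ if $L$ is affinely homeomorphic to the set of invariant nc states for an action of $G$ on a separable unital C*-algebra.
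\begin{enumerate}
\item If $G$ has property (T), then $G$ realizes $L$ if and only if $L$ is an nc Bauer simplex.
\item If $G$ does not have property (T), then $G$ realizes $L$ if and only if $L$ is an nc simplex.
\end{enumerate}
If $G$ is non-compact, then in both cases the C*-algebra can be chosen to be simple and purely infinite.
\end{thm}

The new content is the existence of the actions. It implies, for instance, that every such group without property (T) realizes the noncommutative Poulsen simplex. Metrizability cannot be dropped from (2), for any $G$ (see Example \ref{ex:nonmetrizable}).

Our methods also settle the classical problem.

\begin{thm}\label{thm:main-classical}
Let $G$ be a second countable locally compact group. Up to affine homeomorphism, the nonempty sets of invariant probability measures for actions of $G$ on compact metrizable spaces are precisely the metrizable Bauer simplices if $G$ has property (T), and precisely the metrizable simplices if it does not.
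\end{thm}

For countable groups, it is natural to require the action to be free and minimal. Building on work of Weiss \cite{Wei}, Elek \cite{Elek} showed that every countably infinite group has a free minimal Cantor action with an invariant measure. Minimal models that preserve the whole simplex were constructed for amenable groups by Frej and Huczek \cite{FH}, and invariant measures on Toeplitz subshifts over non-amenable residually finite groups are studied in \cite{CCG}. We obtain a complete answer.

\begin{thm}\label{thm:main-cantor}
Let $G$ be a countably infinite group. Up to affine homeomorphism, the nonempty sets of invariant probability measures for free minimal actions of $G$ on the Cantor set are precisely the metrizable Bauer simplices if $G$ has property (T), and precisely the metrizable simplices if it does not.
\end{thm}

In particular, every countably infinite group has a free, minimal and uniquely ergodic action on the Cantor set. Unlike \cite{Dow,CP}, we do not claim that our actions are subshifts over a finite alphabet.

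The proof of Theorem \ref{thm:main-nc} has two independent parts. First, we realize every metrizable nc simplex by a flow, using a noncommutative version of the block construction of Toeplitz systems. Second, we show that a group without property (T) has a \emph{uniquely ergodic} action carrying a continuous ergodic cocycle with values in $\bR$. Such a cocycle turns any flow into an action of the group with the same invariant nc states. The difficulty is unique ergodicity, since F{\o}lner sets and Rokhlin towers are not available. We will choose the measure to be a ground state of a generic interaction, and then eliminate all other invariant measures by solving a nonlinear equation on the orbits.

\section{Noncommutative simplices and invariant states}

In this section we fix notation and record the results from noncommutative convexity that we require. For further background, see \cite{DK,KS}.

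Throughout, $G$ is a second countable locally compact group. Apart from ideals and hereditary subalgebras, C*-algebras and their homomorphisms are unital, and actions on them are point-norm continuous. A \emph{flow} is an action of $\bR$. A \emph{$G$-space} is a compact metrizable space $Y$ with a continuous action of $G$, and $\rP(Y)^G$ is its set of invariant probability measures.

An \emph{nc state} on a C*-algebra $A$ is a unital completely positive map $A\to\cM_n$, where $\cM_n$ is the algebra of bounded operators on a Hilbert space of dimension $n$, and $n$ runs over the cardinals up to a fixed large bound. The nc states form a compact nc convex set $\rK(A)$, with the point-weak* topology at each level. If $G$ acts on $A$, then $\rK(A)^G$ denotes the set of invariant nc states.

Every compact nc convex set $L$, always assumed nonempty, is the nc state space of the operator system $\rA(L)$ of continuous affine nc functions on $L$. We call $L$ \emph{metrizable} if $\rA(L)$ is separable, and we write $\cong$ for affine homeomorphism. By compactness, a bijective continuous affine nc map is an affine homeomorphism.

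We will use nc simplices only through the next result. Parts (1) and (2) are \cite[Theorems 6.2 and 10.5]{KS}. Part (3) is \cite[Theorems 12.12 and 14.2]{KS} for discrete groups, and is proved in general in \cite[Section 12]{KKM}.

\begin{thm}\label{thm:known}
Let $L$ be a compact nc convex set.
\begin{enumerate}
\item $L$ is an nc simplex if and only if $\rA(L)^{**}$ is unitally completely order isomorphic to a von Neumann algebra.
\item $L$ is an nc Bauer simplex if and only if $L\cong\rK(A)$ for a C*-algebra $A$.
\item If $L\cong\rK(A)^G$ for an action of $G$ on a C*-algebra $A$, then $L$ is an nc simplex. If moreover $G$ has property (T), then $L$ is an nc Bauer simplex.
\end{enumerate}
\end{thm}

Let $\sigma$ be an automorphism of a C*-algebra $C$. The \emph{mapping torus} of period $T>0$ is the C*-algebra $M$ of continuous functions $F:\bR\to C$ satisfying $F(t+T)=\sigma(F(t))$, equipped with the translation flow. The following fact is standard for states.

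\begin{lem}\label{lem:torus}
The formula $\tilde z(F)=\frac1T\int_0^T z(F(t))\,dt$ defines an affine homeomorphism $z\mapsto\tilde z$ from $\rK(C)^\sigma$ onto $\rK(M)^\bR$.
\end{lem}

\begin{proof}
Since $t\mapsto z(F(t))$ is periodic, $\tilde z$ is invariant. For $f\in\rC_c(\bR)$ and $c\in C$, let $F_{f,c}(t)=\sum_{j\in\bZ}f(t-jT)\sigma^j(c)$. These elements span a dense subspace of $M$, and $\tilde z(F_{f,c})=\frac1T(\int f)\,z(c)$. Hence the map is injective.

Let $x\in\rK(M)^\bR$. For $c\geq0$, the map $f\mapsto x(F_{f,c})$ is positive and translation invariant. By the uniqueness of Haar measure, there is a linear map $z$ with $x(F_{f,c})=\frac1T(\int f)\,z(c)$ for all $f$ and $c$. Taking $f\geq0$ with $\sum_jf(t-jT)=1$ shows that $z$ is an nc state. It is invariant because $F_{f,\sigma(c)}=F_{f(\cdot+T),c}$. Thus $x=\tilde z$.
\end{proof}

\section{Flows on C*-algebras}\label{sec:flows}

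In this section we will realize every metrizable nc simplex by a flow. The main step is to write the nc simplex as an inverse limit of nc state spaces, with connecting maps that are averages of homomorphisms.

The first lemma is a reformulation of a theorem of Kirchberg and Wassermann.

\begin{lem}\label{lem:face}
Let $L$ be a metrizable nc simplex. There is a separable C*-algebra $B$ and a positive contraction $h\in B$ such that
\[
L\cong\{x\in\rK(B):x(h)=0\}.
\]
\end{lem}

\begin{proof}
By Theorem \ref{thm:known}(1) and \cite[Proposition 5]{KW} (see also \cite[Example 6.3]{KS}), there is a C*-algebra $B'$ and a closed left ideal $J$ with support projection $1-P\in(B')^{**}$ such that $\rA(L)$ is unitally completely order isomorphic to $B'/(J+J^*)=PB'P$. Let $I=J\cap J^*$.

Suppose that $b\in\cM_k(B')$ is self-adjoint, that $PbP\geq0$ entrywise compressed, and that $\eps>0$. Then there is $d\in I_+$ such that
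\begin{equation}\label{eq:lift}
b+\eps1+1_k\otimes d\geq0.
\end{equation}
Otherwise, the sets of states $\phi$ with $\phi(b+\eps1+1_k\otimes d)\leq0$ are nonempty, compact and downward directed. A state in their intersection vanishes on $1_k\otimes I$, so it is supported by $1_k\otimes P$. It also satisfies $\phi(b)\leq-\eps$, which is impossible.

Start with a separable subalgebra whose compression by $P$ is dense in $PB'P$. Adjoin elements $d$ as in \eqref{eq:lift} for rational $\eps$ and a countable dense set of the relevant matrices $b$ over it, and repeat countably many times. We obtain a separable subalgebra $B$ such that $PBP$ is dense in $PB'P$ and, for $b\in\cM_k(B)$, the element $d$ can be found in $B\cap I$. Let $h$ be a strictly positive contraction in $B\cap I$.

If $x\in\rK(B)$ and $x(h)=0$, then $x$ vanishes on $B\cap I$. By \eqref{eq:lift}, $x(b)\geq0$ whenever $PbP\geq0$, at every matrix level. Hence $x(b)=y(PbP)$ for a unique nc state $y$ on $PB'P$. Conversely, every nc state of this form vanishes at $h$.
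\end{proof}

Let $H=\ell^2(\bN)$, fix a unit vector $e\in H$, and let $\cL$ be the C*-algebra of adjointable operators on the Hilbert $B$-module $H\otimes B$. We identify $B$ with $1\otimes B\subseteq\cL$, and let $\rho:\cL\to B$ be the compression to $e\otimes B$. Note that $\rho$ is the identity on $B$.

\begin{lem}\label{lem:average}
Let $D$ be a separable C*-algebra, let $\psi:D\to B$ be unital and completely positive, and let $k\geq1$. There are homomorphisms $\pi_0,\dots,\pi_{k-1}:D\to\cL$ such that $\rho\pi_i=\psi$ and $\|\frac1k\sum_i\pi_i-\psi\|\leq4/\sqrt k$.
\end{lem}

\begin{proof}
By Kasparov's Stinespring theorem \cite[Theorem 5.6]{Lan}, $D$ acts on a countably generated Hilbert $B$-module containing a vector $\xi$ with $\langle\xi,d\xi\rangle=\psi(d)$. The submodule $\xi B$ is complemented and isomorphic to $B$. Add a copy of $H\otimes B$, on which $D$ acts through a representation on $H$, and apply the stabilization theorem \cite[Theorem 6.2]{Lan} to the complement of $\xi B$. This gives a homomorphism $\pi:D\to\cL$ with $\rho\pi=\psi$.

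Choose mutually orthogonal projections $q_0,\dots,q_{k-1}$ on $H$ of infinite rank with $q_ie=0$. Choose unitaries $U_i:H\to H\otimes H$ with $U_i\eta=\eta\otimes e$ for $\eta\in(1-q_i)H$, and let
\[
\pi_i(d)=(U_i\otimes1)^*(1_H\otimes\pi(d))(U_i\otimes1).
\]
The element $r_i=\pi_i(d)-\psi(d)$ satisfies $(1-q_i)r_i(1-q_i)=0$. Hence $\rho(r_i)=0$ and $r_i=q_ir_i+(1-q_i)r_iq_i$. Since $\|r_i\|\leq2\|d\|$ and the $q_i$ are orthogonal, both $\sum q_ir_i$ and $\sum(1-q_i)r_iq_i$ have norm at most $2\sqrt k\|d\|$.
\end{proof}

\begin{prop}\label{prop:inverse-limit}
Let $L$ be a metrizable nc simplex. For $n\geq0$, there are separable C*-algebras $B_n$, integers $k_n\geq2$ and homomorphisms $\pi_{n,i}:B_n\to B_{n+1}$, $0\leq i<k_n$, such that, with $\tau_n=\frac1{k_n}\sum_i\pi_{n,i}$,
\[
L\cong\{(x_n):x_n\in\rK(B_n),\ x_n=x_{n+1}\tau_n\text{ for all }n\}.
\]
\end{prop}

\begin{proof}
Identify $L$ with the set in Lemma \ref{lem:face}. Fix a state $\omega\in L$, let $a=1-h$, and define a unital completely positive map $\theta:B\to B$ by
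\[
\theta(b)=aba+\omega(b)(1-a^2).
\]
If $x\in L$, then $x(a)=x(a^2)=1$, so $a$ is in the multiplicative domain of $x$ and $x\theta=x$. Also, $\theta^r(h)=a^{2r}h\to0$ in norm.

Let $B_0=B$ and $k_n=n+2$. Given $B_n\subseteq\cL$, apply Lemma \ref{lem:average} to $\theta\rho|_{B_n}$ to obtain the $\pi_{n,i}$, and let $B_{n+1}$ be generated by $B$ and their ranges. On $B_n$ we have $\rho\tau_n=\theta\rho$ and $\|\tau_n-\theta\rho\|\leq4/\sqrt{k_n}$. In particular, each $x\in L$ gives a compatible sequence $x_n=x\rho|_{B_n}$, and this assignment is injective.

Conversely, let $(x_n)$ be compatible and let $y_n=x_n|_B$. Suppose that $b\in B_n$ and $\rho(b)=0$. For $m>n$, the element $b_m=\tau_{m-1}\cdots\tau_n(b)$ satisfies $\rho(b_m)=0$, so
\[
\|x_n(b)\|=\|x_{m+1}(\tau_m(b_m))\|\leq4\|b\|/\sqrt{k_m}\to0.
\]
Hence $x_n=y_n\rho$, and therefore $y_n=y_{n+1}\theta$. It follows that $y_n(h)=y_{n+r}(\theta^r(h))\to0$ as $r\to\infty$. Thus $y_n\in L$ for all $n$, and $y_n=y_{n+1}\theta=y_{n+1}$.
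\end{proof}

In the classical construction \cite{Dow}, words of one level are concatenated to form the words of the next level. In the next proof, the homomorphisms $\pi_{n,i}$ list the subwords in such a concatenation.

\begin{thm}\label{thm:flow}
For every metrizable nc simplex $L$, there is a flow on a separable C*-algebra $A$ with $\rK(A)^\bR\cong L$.
\end{thm}

\begin{proof}
Take the data from Proposition \ref{prop:inverse-limit}. Let $C_n$ be the unital full free product of copies $B_n^{(j)}$, $j\in\bZ$, of $B_n$, and let $\sigma_n$ be the shift $b^{(j)}\mapsto b^{(j+1)}$. Define homomorphisms $\Pi_n:C_n\to C_{n+1}$ by
\[
\Pi_n\big(b^{(k_nj+i)}\big)=\pi_{n,i}(b)^{(j)},\qquad j\in\bZ,\ 0\leq i<k_n.
\]
Then $\Pi_n\sigma_n^{k_n}=\sigma_{n+1}\Pi_n$. Let $A_n$ be the mapping torus of $\sigma_n$ of period $T_n=k_0\cdots k_{n-1}$. The map $F\mapsto\Pi_n\circ F$ is an equivariant homomorphism $A_n\to A_{n+1}$. Let $A$ be the inductive limit, with the limit flow.

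By Lemma \ref{lem:torus}, $\rK(A)^\bR$ is identified with the set of sequences $z_n\in\rK(C_n)^{\sigma_n}$ satisfying
\begin{equation}\label{eq:compatible}
z_n=\frac1{k_n}\sum_{0\leq i<k_n}z_{n+1}\Pi_n\sigma_n^i.
\end{equation}
The marginals $x_n(b)=z_n(b^{(0)})$ then satisfy $x_n=x_{n+1}\tau_n$. It remains to show that $(z_n)\mapsto(x_n)$ is a bijection onto the compatible sequences.

For $m>n$ and $k=T_m/T_n$, iterating \eqref{eq:compatible} gives
\[
z_n=\frac1k\sum_{0\leq i<k}z_m\Pi_{m-1}\cdots\Pi_n\sigma_n^i.
\]
Let $w$ belong to the algebra generated by $B_n^{(0)},\dots,B_n^{(s)}$. For $0\leq i<k-s$, the element $\Pi_{m-1}\cdots\Pi_n\sigma_n^i(w)$ lies in $B_m^{(0)}$. So $x_m$ determines $z_n(w)$ up to an error of $2s\|w\|/k$. Letting $m\to\infty$, and using invariance and density, we see that $(x_n)$ determines $(z_n)$.

Now let $(x_n)$ be compatible and fix $m$. For $n\geq m$, let $z_n$ be the composition of $x_n$ with the homomorphism $C_n\to B_n$ that is the identity on every copy. For $n<m$, define $z_n$ by \eqref{eq:compatible}. Each $z_n$ is invariant with marginal $x_n$. A cluster point of these sequences as $m\to\infty$ satisfies \eqref{eq:compatible} for all $n$ and has the required marginals.
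\end{proof}

\section{Stable sets of invariant measures}\label{sec:stable}

In this section we will give a condition on a set of invariant measures which guarantees that, after enlarging the algebra of continuous functions, no other invariant measures remain.

Fix a symmetric probability measure $p$ on $G$ that is equivalent to Haar measure. For a probability measure $m$ on a $G$-space $Y$, let
\[
V(m)=\int_G\|gm-m\|\,dp(g),
\]
where the norm is the total variation norm. If $m=\chi\nu$ with $\nu$ invariant, then $\|gm-m\|=\|\chi\circ g-\chi\|_{\rL^1(\nu)}$.

\begin{defn}
Let $\cF\subseteq\rP(Y)^G$ be nonempty, closed and convex. A \emph{Reiter sequence} for $\cF$ is a sequence $(m_k)$ of probability measures, each absolutely continuous with respect to some member of $\cF$, such that $V(m_k)\to0$. We say that $\cF$ is \emph{stable} if it contains every weak* cluster point of every Reiter sequence for $\cF$.
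\end{defn}

For a Reiter sequence, $\int\|gm_k-m_k\|\,dq(g)\to0$ for every finite measure $q\ll p$. Integrating the inequality $\|gm-m\|\leq\|ghm-m\|+\|hm-m\|$ in $h$ then shows that $\|gm_k-m_k\|\to0$ for every $g$. In particular, cluster points are invariant.

For the rest of this section, let $\cF$ be stable. Let $\cB$ be the C*-algebra of bounded Borel functions on $Y$, modulo those that vanish $\nu$-almost everywhere for every $\nu\in\cF$. For $f\in\cB$, let
\[
N(f)=\sup\limsup_k m_k(|f|),
\]
where the supremum is over all Reiter sequences. This is an invariant seminorm, monotone in $|f|$, and $\nu(|f|)\leq N(f)\leq\|f\|$ for $\nu\in\cF$. By Fubini's theorem, for a finite measure $q\ll p$,
\begin{equation}\label{eq:N-average}
N\Big(\int_G|f|\circ a\,dq(a)\Big)\leq q(G)N(f).
\end{equation}

Let $\cU$ be the set of $f\in\cB$ such that $f$ is an $N$-limit of continuous functions and $g\mapsto f\circ g$ is norm continuous. This is an invariant C*-subalgebra of $\cB$. For real $f\in\cU$, the function $\nu\mapsto\nu(f)$ is continuous on $\cF$, and every Reiter sequence satisfies
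\begin{equation}\label{eq:limsup}
\limsup_k m_k(f)\leq\max_{\nu\in\cF}\nu(f).
\end{equation}
Indeed, both assertions hold for continuous $f$ and pass to $N$-limits. In particular, $N(f)=\max_{\nu\in\cF}\nu(|f|)$ for $f\in\cU$.

Given constants $\eps,C>0$ and a real Borel function $u$ on $Y$, not necessarily bounded, we define bounded functions
\[
\Delta u(y)=\int_G\tanh\big(u(gy)-u(y)\big)\,dp(g),\qquad R(u)=\eps\tanh u-2C\Delta u.
\]
If $u\in\cU$, then $\Delta u$ is a Bochner integral in $\cU$, so $R(u)\in\cU$. The next result is an analogue of the $\rL^1$ contraction principle for semilinear elliptic equations (cf.\ \cite{BS}).

\begin{lem}\label{lem:contraction}
For real Borel functions $u$ and $v$,
\[
\eps N(\tanh u-\tanh v)\leq N(R(u)-R(v)).
\]
\end{lem}

\begin{proof}
Let $s=\operatorname{sgn}(u-v)$ and
\[
\eta(y,g)=\tanh(u(gy)-u(y))-\tanh(v(gy)-v(y)).
\]
Then $|\eta|\leq2$ and $\eta(gy,g^{-1})=-\eta(y,g)$. Since $\eta(y,g)$ has the same sign as $(u-v)(gy)-(u-v)(y)$, we also have $(s(y)-s(gy))\eta(y,g)\leq0$.

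For a probability measure $m$, let $I=\iint s(y)\eta(y,g)\,dm(y)\,dp(g)$. Replacing $g$ by $g^{-1}$, and then $m$ by $gm$, gives
\[
I\leq-\iint s(gy)\eta(y,g)\,dm(y)\,dp(g)+2V(m).
\]
Adding $I$ to both sides shows that $I\leq V(m)$. Now
\[
\eps|\tanh u-\tanh v|=s\,(R(u)-R(v))+2Cs\,(\Delta u-\Delta v),
\]
so $\eps\,m(|\tanh u-\tanh v|)\leq m(|R(u)-R(v)|)+2CV(m)$. Apply this along Reiter sequences.
\end{proof}

\begin{lem}\label{lem:solution}
Let $f\in\cU$ be real and let $\eps>\max_{\nu\in\cF}|\nu(f)|$. There is $C>0$, a real Borel function $u$ and a sequence of real $u_j\in\cU$ such that $R(u)=f$ in $\cB$ and $N(\min(1,|u-u_j|))\to0$.
\end{lem}

\begin{proof}
Choose $\eps_0$ with $\max_{\cF}|\nu(f)|<\eps_0<\eps$. We claim there is $C>0$ such that for all $\nu\in\cF$ and all real $v\in\rL^1(\nu)$,
\begin{equation}\label{eq:iso}
|\nu(vf)|\leq\eps_0\nu(|v|)+C\int_G\nu(|v\circ g-v|)\,dp(g).
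\end{equation}
The right side is additive over the positive and negative parts of $v$, so it suffices to consider probability densities. If no $C$ works, there are probability measures $m_k\ll\nu_k\in\cF$ with $|m_k(f)|>\eps_0+kV(m_k)$. These form a Reiter sequence, contradicting \eqref{eq:limsup} for $f$ or $-f$.

Let $\lambda>0$, and choose $\delta>0$ with $\delta(\lambda+\eps+2C)\leq1$. Since $\tanh$ is increasing and $1$-Lipschitz, the map
\[
\Gamma(v)=v-\delta(\lambda v+R(v)-f)
\]
is order preserving on the real part of $\cU$. It satisfies $\Gamma(v+t)\leq\Gamma(v)+(1-\delta\lambda)t$ for constants $t\geq0$. Hence it is a strict contraction in norm. Taking $\lambda=2^{-j}$, we obtain real $u_j\in\cU$ with
\begin{equation}\label{eq:uj}
2^{-j}u_j+R(u_j)=f.
\end{equation}

Let $\nu\in\cF$. Multiply \eqref{eq:uj} by $u_j$ and integrate. By the invariance of $\nu$ and the symmetry of $p$,
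\[
-2\nu(u_j\Delta u_j)=\int_G\nu\big((u_j\circ g-u_j)\tanh(u_j\circ g-u_j)\big)\,dp(g).
\]
Write $D_j=\int\nu(|u_j\circ g-u_j|)\,dp(g)$. Using $t\tanh t\geq|t|-1$ and \eqref{eq:iso},
\[
\eps(\nu(|u_j|)-1)+C(D_j-1)\leq\eps_0\nu(|u_j|)+CD_j.
\]
Therefore $N(u_j)\leq M:=(\eps+C)/(\eps-\eps_0)$ for all $j$.

By \eqref{eq:uj}, $N(R(u_j)-f)\leq2^{-j}M$. So Lemma \ref{lem:contraction} gives $\sum_jN(\tanh u_{j+1}-\tanh u_j)<\infty$. Hence for each $\nu\in\cF$, the sequence $u_j$ converges $\nu$-almost everywhere in $[-\infty,\infty]$, and the limit is finite almost everywhere by Fatou's lemma. Let $u$ be the limit where it exists and is finite, and zero elsewhere. By Fubini's theorem and dominated convergence, $R(u)=f$.

Applying Lemma \ref{lem:contraction} again, $N(\tanh u-\tanh u_j)\to0$. For each $T>0$ there is a constant $C_T$ such that
\[
\min(1,|s-t|)\leq|t|/T+C_T|\tanh s-\tanh t|,\qquad s,t\in\bR.
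\]
Thus $\limsup_jN(\min(1,|u-u_j|))\leq M/T$ for every $T$.
\end{proof}

A \emph{coboundary} in an invariant subalgebra $D\subseteq\cU$ is a finite sum of elements $w\circ g-w$ with $w\in D$ real and $g\in G$.

\begin{thm}\label{thm:coboundary}
Let $f\in\cU$ be real. The distance from $f$ to the coboundaries in $\cU$ is $\max_{\nu\in\cF}|\nu(f)|$.
\end{thm}

\begin{proof}
The positive and negative parts of an invariant hermitian functional are invariant. So by the Hahn-Banach theorem, the distance is the supremum of $|\phi(f)|$ over the invariant states $\phi$ on $\cU$. Fix such a state and $\eps>\max_\cF|\nu(f)|$. We must show that $|\phi(f)|\leq\eps$.

Take $C$, $u$ and $u_j$ from Lemma \ref{lem:solution}. Identify $\rL^1(G\times G)$ with the absolutely continuous measures on $G\times G$, and for such a measure $\sigma$ let
\[
\Theta(\sigma)=\int\tanh(u\circ b-u\circ a)\,d\sigma(a,b)\in\cB.
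\]
Then $\|\Theta(\sigma)\|\leq\|\sigma\|$ and $\Theta(\sigma)\circ h=\Theta(\sigma^h)$, where $\sigma^h$ is the image of $\sigma$ under $(a,b)\mapsto(ah,bh)$. Hence $h\mapsto\Theta(\sigma)\circ h$ is norm continuous. Replacing $u$ by $u_j$ gives an element of $\cU$ that differs from $\Theta(\sigma)$ by at most $2\int(e_j\circ a+e_j\circ b)\,d|\sigma|$, where $e_j=\min(1,|u-u_j|)$. It follows from \eqref{eq:N-average} that $\Theta(\sigma)\in\cU$.

Write $\phi(\Theta(\sigma))=\int\kappa\,d\sigma$ with $\kappa\in\rL^\infty(G\times G)$. Since $\phi$ is invariant, $\kappa$ is invariant under simultaneous right translation, so $\kappa(a,b)=\kappa_0(ba^{-1})$ almost everywhere for some $\kappa_0\in\rL^\infty(G)$. Since $\tanh$ is odd, $\kappa(a,b)=-\kappa(b,a)$, and so $\kappa_0(g^{-1})=-\kappa_0(g)$ almost everywhere.

Let $\sigma_0$ be the image of $p\times p$ under $(a,g)\mapsto(a,ga)$. Then $\phi(\Theta(\sigma_0))=\int\kappa_0\,dp=0$. Averaging the translates of the equation $R(u)=f$ gives
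\[
\int_Gf\circ a\,dp(a)+2C\Theta(\sigma_0)=\eps\int_G\tanh(u\circ a)\,dp(a).
\]
The left side belongs to $\cU$ and $\phi$ takes the value $\phi(f)$ on it. The right side has norm at most $\eps$.
\end{proof}

\begin{defn}
A separable invariant subalgebra $D\subseteq\cU$ is \emph{saturated} if the distance from each real $f\in D$ to the coboundaries in $D$ is $\max_{\nu\in\cF}|\nu(f)|$.
\end{defn}

It suffices to check this condition on a dense set of $f$.

\begin{cor}\label{cor:saturated}
Every separable subset of $\cU$ lies in a saturated subalgebra. The invariant states on a saturated subalgebra are precisely the restrictions of the measures in $\cF$.
\end{cor}

\begin{proof}
The invariant subalgebra generated by a separable subset of $\cU$ is separable. Adjoin the functions making up the coboundaries provided by Theorem \ref{thm:coboundary}, for a countable dense set of $f$ and errors tending to zero. Repeating this countably many times proves the first assertion.

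If $\phi$ is an invariant state on a saturated subalgebra $D$, then $|\phi(f)|\leq\max_\cF|\nu(f)|$ for real $f\in D$. Applying this to $f+\|f\|$ gives $\phi(f)\leq\max_\cF\nu(f)$. The restrictions of the measures in $\cF$ form a compact convex set, so $\phi$ belongs to it by the Hahn-Banach theorem.
\end{proof}

\section{Ground states}\label{sec:ground}

In this section we will produce stable sets consisting of a single measure. Generic uniqueness of minimizing measures is a familiar theme in statistical mechanics (see \cite{Isr}), and its connection with unique ergodicity for $\bZ^d$ was observed by Radin \cite{Rad}. For a general group, we replace surgery on large boxes by surgery with an independent copy of the process.

Let $\Omega=\{\omega\in\rL^\infty(G):0\leq\omega\leq1\}$, with the weak* topology and the action $(g\omega)(h)=\omega(hg)$. Both $\Omega$ and $Y=\Omega^\bN$ are $G$-spaces with fixed points. For $y,z\in Y$, let $\{y\neq z\}$ denote the set of $g\in G$ such that $y_n(g)\neq z_n(g)$ for some $n$. It is defined up to a null set.

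The real polynomials in the functions $y\mapsto\int y_n\psi$, for $n\in\bN$ and real $\psi\in\rL^1(G)$, are dense in $\rC(Y,\bR)$. For each such polynomial $f$ there is $\rho\in\rL^1(G)_+$ with
\begin{equation}\label{eq:local}
|f(y)-f(z)|\leq\int_{\{y\neq z\}}\rho(g)\,dg,\qquad y,z\in Y.
\end{equation}
Choose a sequence of these polynomials $f_j$ with dense span, scaled so that $\|f_j\|\leq1$ and the corresponding $\rho_j$ have integral at most $1$. For $t$ in the real Banach space $\ell^1$, the function $H_t=\sum t_jf_j$ satisfies \eqref{eq:local} with $\rho=\sum|t_j|\rho_j$. Let $\cF_t$ be the set of \emph{ground states} of $H_t$, meaning the measures that minimize $\mu(H_t)$ over $\rP(Y)^G$. It is a nonempty closed face.

\begin{prop}\label{prop:ground-stable}
For every $t\in\ell^1$, the set $\cF_t$ is stable.
\end{prop}

\begin{proof}
Write $H=H_t$ and let $\gamma$ be the minimum value. Fix $\mu\in\cF_t$ and a Borel set $E\subseteq Y$. Define $\Psi:Y\times Y\to Y$ by
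\[
\Psi(y,z)_n(g)=\begin{cases}z_n(g)&\text{if }gy\in E,\\ y_n(g)&\text{if }gy\notin E.\end{cases}
\]
This map is Borel and equivariant, so $\Psi_*(\mu\times\mu)$ is invariant. Comparing $\Psi(y,z)$ with $z$ if $y\in E$, and with $y$ otherwise, \eqref{eq:local} gives
\[
H(\Psi(y,z))\leq H(y)+1_E(y)(H(z)-H(y))+\int_G|1_E(gy)-1_E(y)|\rho(g)\,dg.
\]
The integral of the left side against $\mu\times\mu$ is at least $\gamma=\mu(H)$. Therefore
\[
\int_E(H-\gamma)\,d\mu\leq\int_G\mu(|1_E\circ g-1_E|)\rho(g)\,dg.
\]
Let $m=\chi\mu$ be a probability measure. Taking $E=\{\chi>s\}$ and integrating over $s>0$, we obtain
\[
m(H)-\gamma\leq\int_G\|gm-m\|\rho(g)\,dg.
\]
The right side tends to zero along any Reiter sequence for $\cF_t$. So every cluster point is an invariant measure that minimizes $H$.
\end{proof}

\begin{prop}\label{prop:generic}
Let $U_1,U_2,\dots$ be open subsets of $\rP(Y)^G$. Suppose that for each $i$ and all sufficiently large $l$, every ergodic measure on $\Omega^l$ is the projection of an ergodic measure in $U_i$. Then there is $\mu\in\bigcap_iU_i$ such that $\{\mu\}$ is stable.
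\end{prop}

\begin{proof}
For open $U\subseteq\rP(Y)^G$, let $O(U)=\{t\in\ell^1:\cF_t\subseteq U\}$. This set is open, by compactness. We claim that if $\cF_t\cap U$ contains an ergodic measure $\mu$, then $t$ is in the closure of $O(U)$.

Since $\mu$ is extreme, Milman's theorem implies that it is not in the closed convex hull of $\rP(Y)^G\setminus U$. Hence there is $s\in\ell^1$ with $\mu(H_s)<\nu(H_s)$ for all invariant $\nu\notin U$. Then $\mu(H_{t+\delta s})<\nu(H_{t+\delta s})$ for all such $\nu$ and all $\delta>0$. So $t+\delta s\in O(U)$, proving the claim.

If $t$ is finitely supported, then $H_t$ depends only on the first $l$ coordinates for large $l$. Project an extreme point of $\cF_t$ to $\Omega^l$, and lift it to an ergodic measure in $U_i$. The lift belongs to $\cF_t$. By the claim, $O(U_i)$ is dense.

Fix a metric on $\rP(Y)^G$. The claim also shows that the union of the sets $O(U)$, over open $U$ of diameter less than $1/i$, is dense. By the Baire category theorem, there is $t$ such that $\cF_t$ is a singleton contained in every $U_i$. Now apply Proposition \ref{prop:ground-stable}.
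\end{proof}

\section{Ergodic cocycles}\label{sec:cocycles}

In this section we will construct the cocycle that transfers flows to actions of $G$. This is the only place where the failure of property (T) is used.

Let $\Lambda$ be $\bR$ or $\bZ$, with Haar measure $\lambda$. A \emph{cocycle} on a $G$-space $Z$ is a map $c:G\times Z\to\Lambda$ with $c(gh,z)=c(g,hz)+c(h,z)$. It is \emph{ergodic} for an invariant measure $\mu$ if every function in $\rL^\infty(\mu\times\lambda)$ that is invariant under the skew product $g(z,s)=(gz,s+c(g,z))$ is constant.

Recall that the product of a weakly mixing probability measure preserving action with an ergodic one is ergodic. The next lemma is a form of the Connes-Weiss theorem \cite{CW}. Let $\nu_\infty\in\rP(\Omega)^G$ be the distribution of a constant function whose value is uniformly distributed on $[0,1]$.

\begin{lem}\label{lem:connes-weiss}
If $G$ does not have property (T), then there are weakly mixing measures $\nu_k\in\rP(\Omega)^G$ converging to $\nu_\infty$.
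\end{lem}

\begin{proof}
By the theorem of Bekka and Valette \cite{BV} (see also \cite[Section 2.12]{BHV}), $G$ has an orthogonal representation on a separable Hilbert space with almost invariant unit vectors $v_k$ and no nonzero finite-dimensional subrepresentation. The associated Gaussian action on a probability space $W$ is weakly mixing (see \cite[Section 6.3 and Appendix A.7]{BHV}).

Let $\xi_k:W\to[0,1]$ be the composition of the Gaussian variable of $v_k$ with the normal distribution function. Then $\xi_k$ is uniformly distributed and $\|\xi_k\circ g-\xi_k\|_1\to0$ for every $g$. Let $\nu_k$ be the distribution of the function $g\mapsto\xi_k(gw)$. It is a factor of $W$, and hence is weakly mixing. For $\psi\in\rL^1(G)$, the variables $\int\psi(g)(\xi_k(gw)-\xi_k(w))\,dg$ tend to zero in $\rL^1(W)$. Thus $\nu_k\to\nu_\infty$.
\end{proof}

\begin{thm}\label{thm:cocycle}
Suppose that $G$ does not have property (T). There is a $G$-space $Z$ with a unique invariant probability measure $\mu$ and a continuous cocycle $c:G\times Z\to\bR$ that is ergodic for $\mu$. The measure $\mu$ has full support. If $G$ is countable and discrete, the action can be taken to be essentially free.
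\end{thm}

\begin{proof}
We first define a cocycle on $Y=\Omega^\bN$. By \cite{Str}, $G$ has a compatible left invariant metric with compact closed balls. Let $\ell(g)$ be the distance from $g$ to the identity. Fix a probability density $\psi\in\rL^1(G)$, and define $\phi_n:\Omega\to[0,n]$ by
\[
\phi_n(\omega)=\max_{g\in G}\Big(n\int_G\omega(hg)\psi(h)\,dh-2^{-n}\ell(g)\Big).
\]
The maximum can be taken over the compact set $\{\ell\leq n2^n\}$, so $\phi_n$ is continuous. Moreover, $|\phi_n(g\omega)-\phi_n(\omega)|\leq2^{-n}\ell(g)$, and $\phi_n(\omega)=ns$ if $\omega$ is the constant $s$. Hence
\[
c(g,y)=\sum_{n\geq1}\big(\phi_n(gy_n)-\phi_n(y_n)\big)
\]
is a continuous cocycle on $Y$.

For real $\xi\in\rC_c(Y\times\bR)$ and $\mu\in\rP(Y)^G$, let $d_\mu(\xi)$ be the distance in $\rL^1(\mu\times\lambda)$ from $\xi$ to the span of the functions $\zeta\circ g-\zeta$, for real $\zeta\in\rC_c(Y\times\bR)$, where $G$ acts by the skew product. As an infimum of continuous functions, $d_\mu(\xi)$ is upper semicontinuous in $\mu$. By duality,
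\begin{equation}\label{eq:duality}
d_\mu(\xi)=\sup\Big\{\int\xi w\,d(\mu\times\lambda):w\text{ is real and invariant},\ |w|\leq1\Big\}.
\end{equation}
Choose a countable set $\Xi$ of such functions $\xi$, each depending on $s$ and finitely many coordinates of $y$, that is dense in real $\rL^1(\mu\times\lambda)$ for every $\mu$. For $\xi\in\Xi$ and $i\geq1$, the set
\[
U_{\xi,i}=\Big\{\mu:d_\mu(\xi)<\Big|\int\xi\,d(\mu\times\lambda)\Big|+1/i\Big\}
\]
is open. If $\mu$ lies in all of these sets, then \eqref{eq:duality} shows that every bounded invariant function annihilates every integrable function of integral zero. So $c$ is ergodic for $\mu$.

We verify the hypothesis of Proposition \ref{prop:generic} for $U_{\xi,i}$. Suppose that $\xi$ involves only the first $l$ coordinates, and let $\mu_0$ be ergodic on $\Omega^l$. For $n>l$, let $\mu_{n,k}$ be the product of $\mu_0$, the measure $\nu_k$ from Lemma \ref{lem:connes-weiss} in coordinate $n$, and the point mass at $0$ in all other coordinates. This measure is ergodic.

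Let $\Phi_0(y)=\sum_{j\leq l}\phi_j(y_j)$ and $\Phi(y)=\Phi_0(y)+\phi_n(y_n)$. On the support of $\mu_{n,k}$ we have $c(g,y)=\Phi(gy)-\Phi(y)$. By ergodicity, the bounded invariant functions for the skew product are those of the form $w_0(s-\Phi(y))$. Setting $\eta(s)=\int\xi(y,s+\Phi_0(y))\,d\mu_0(y)$, we have $\eta\in\rC_c(\bR)$, and \eqref{eq:duality} becomes
\[
d_{\mu_{n,k}}(\xi)=\int_\bR\Big|\int_\Omega\eta(s+\phi_n(\omega))\,d\nu_k(\omega)\Big|\,ds.
\]
As $k\to\infty$, this converges to $\int_\bR|\frac1n\int_0^n\eta(s+r)\,dr|\,ds$. As $n\to\infty$, the latter converges to $|\int\eta|=|\int\xi\,d(\mu_{n,k}\times\lambda)|$. Hence $\mu_{n,k}\in U_{\xi,i}$ for suitable $n$ and $k$.

If $G$ is countable and discrete, then it is infinite, and we also include the open sets $\{\mu:\mu(\operatorname{Fix}g)<1/i\}$ for $g\neq e$. They satisfy the hypothesis, as we see by placing the Bernoulli measure on $\Omega=[0,1]^G$ with Lebesgue marginals in coordinate $l+1$.

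Proposition \ref{prop:generic} now gives $\mu$ such that $\{\mu\}$ is stable, $c$ is ergodic for $\mu$, and $\mu$ is essentially free in the countable case. By Corollary \ref{cor:saturated}, the image of $\rC(Y)$ in $\rL^\infty(\mu)$ lies in a saturated subalgebra $\rC(Z)$. Then $Z$ is a $G$-space whose only invariant probability measure is the one induced by $\mu$. This measure has full support since $\mu$ is faithful on $\rL^\infty(\mu)$. The continuous equivariant map $Z\to Y$ is a measure isomorphism, since $\rC(Y)$ is $\rL^1$-dense in $\rC(Z)$. Pulling back $c$ to $Z$ completes the proof.
\end{proof}

Let $c:G\times Z\to\Lambda$ be a continuous cocycle and let $\alpha$ be an action of $\Lambda$ on a separable C*-algebra $A$. Then $G$ acts on $\rC(Z,A)$ by
\[
(g^{-1}F)(z)=\alpha_{c(g,z)}(F(gz)).
\]
If $A=\rC(X)$ for a $\Lambda$-space $X$, this corresponds to the action $g(z,x)=(gz,c(g,z)x)$ on $Z\times X$.

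\begin{prop}\label{prop:transfer}
Suppose that $\mu$ is the unique invariant probability measure on $Z$ and that $c$ is ergodic for $\mu$. Then $x\mapsto\mu\otimes x$ is an affine homeomorphism from $\rK(A)^\Lambda$ onto $\rK(\rC(Z,A))^G$.
\end{prop}

\begin{proof}
The map is clearly injective with invariant values. Let $\phi$ be an invariant state on $\rC(Z,A)$. Its restriction to $\rC(Z)$ is $\mu$, so $\phi(F)=\int\phi_z(F(z))\,d\mu(z)$ for an essentially unique measurable family of states $\phi_z$ on $A$. Invariance says that for each $g$, $\phi_{gz}=\phi_z\circ\alpha_{c(g,z)}$ almost everywhere.

It follows that for $a\in A$, the function $(z,s)\mapsto\phi_z(\alpha_{-s}(a))$ is invariant under the skew product, and so is essentially constant. Since it is continuous in $s$ and $A$ is separable, $\phi_z$ is almost everywhere equal to a single $\Lambda$-invariant state.

Now let $y$ be an invariant nc state and let $x=y|_A$. Applying the above to the compositions of $y$ with vector states shows that $x$ is $\Lambda$-invariant and $y=\mu\otimes x$.
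\end{proof}

\section{Simple C*-algebras}

In this section we will show that, for non-compact groups, requiring the C*-algebra to be simple imposes no restriction on the invariant nc states. We use a construction of Kumjian \cite{Kum}, whose equivariant form appears in work of Meyer \cite{Mey}.

\begin{prop}\label{prop:simple}
Suppose that $G$ is non-compact and acts on a separable C*-algebra $A$. Then the action extends to a separable, simple and purely infinite C*-algebra $A'\supseteq A$ in such a way that restriction is an affine homeomorphism $\rK(A')^G\to\rK(A)^G$.
\end{prop}

\begin{proof}
Let $\pi_0$ be a faithful representation of $A$ of infinite multiplicity on a separable Hilbert space $H_0$. On $H=\rL^2(G,H_0)$, let $(\pi(a)\xi)(g)=\pi_0(g^{-1}a)\xi(g)$ and let $\lambda_g$ be left translation. The pair $(\pi,\lambda)$ is covariant, and $\pi$ is faithful with no nonzero compact operator in its range.

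Let $A'$ be the Toeplitz algebra of the Hilbert bimodule $H\otimes A$, with left action given by $\pi$. By \cite[Proposition 2.1 and Theorem 2.8]{Kum}, it is simple and purely infinite. It is generated by $A$ and the creation operators $s_\xi$, $\xi\in H$, which satisfy $s_\xi^*s_\eta=\langle\eta,\xi\rangle1$ and $as_\xi=s_{\pi(a)\xi}$. Thus the words
\[
s_{\xi_1}\cdots s_{\xi_m}\,a\,s_{\eta_n}^*\cdots s_{\eta_1}^*
\]
span a dense subspace. The diagonal action on $H\otimes A$ induces an extension of the action to $A'$ with $gs_\xi=s_{\lambda_g\xi}$. Compression to the degree zero summand of the Fock module is an equivariant conditional expectation onto $A$, so restriction is surjective.

Let $x\in\rK(A')^G$. A compactly supported unit vector $\xi$ has infinitely many mutually orthogonal translates. Hence so does the projection $s_\xi s_\xi^*$, and $x(s_\xi s_\xi^*)=0$. By density this holds for all $\xi$. By the Schwarz inequality, $x$ vanishes on every word with $m+n>0$. So restriction is injective.
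\end{proof}

\section{Minimal Cantor actions}\label{sec:minimal}

In this section $G$ is a countably infinite discrete group. We will show that the simplices realized by $G$ can be realized by free minimal Cantor actions. The amenable and non-amenable cases require different arguments.

\subsection{Amenable groups}

We begin with a way to improve a minimal system without changing it measurably.

\begin{lem}\label{lem:regularize}
Let $Y$ be a minimal $G$-space with a unique invariant probability measure $\mu$, and suppose that $\mu$ is essentially free. Any countable family of bounded, almost everywhere continuous functions on $Y$ is contained in an invariant algebra $\rC(Y')$ with $\rC(Y)\subseteq\rC(Y')\subseteq\rL^\infty(\mu)$, where $Y'$ is a free, minimal and uniquely ergodic Cantor $G$-space.
\end{lem}

\begin{proof}
Let $\cR$ be the complex span of the real $f\in\rL^\infty(\mu)$ such that for every $\eps>0$ there are continuous $f_1\leq f\leq f_2$ with $\mu(f_2-f_1)<\eps$. This is an invariant C*-algebra containing the bounded, almost everywhere continuous functions. It is generated by projections, since $1_{\{f>t\}}\in\cR$ whenever $f\in\cR$ is real and $\mu(f=t)=0$.

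Let $\rC(Y')$ be any separable invariant algebra between $\rC(Y)$ and $\cR$. The state $\mu$ has a unique extension from $\rC(Y)$ to $\rC(Y')$, so $Y'$ is uniquely ergodic. Every nonzero positive element of $\rC(Y')$ dominates a nonzero positive element of $\rC(Y)$, so $Y'$ is minimal.

For $g\neq e$, cover $Y\setminus\operatorname{Fix}g$ by open sets $O_1,O_2,\dots$ with null boundaries such that $gO_i\cap O_i=\emptyset$. Colour these points in stages: at stage $i$, give each uncoloured $y\in O_i$ the least colour in $\{1,2,3\}$ not already given to $gy$ or $g^{-1}y$. On $O_i$, the colour depends on the membership of finitely many translates of $y$ in $O_1,\dots,O_i$. So the colouring is almost everywhere continuous. It gives three projections in $\cR$ with sum $1$, each orthogonal to its translate by $g$.

Let $\rC(Y')$ be generated by the translates of these projections, for all $g\neq e$, and of countably many further projections in $\cR$ generating an algebra that contains $\rC(Y)$ and the given functions. Then $Y'$ is free and totally disconnected. Being infinite and minimal, it is a Cantor set.
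\end{proof}

\begin{prop}\label{prop:amenable}
If $G$ is amenable, then every metrizable simplex is affinely homeomorphic to $\rP(X)^G$ for a free minimal Cantor $G$-space $X$.
\end{prop}

\begin{proof}
An infinite discrete amenable group does not have property (T). Take $Z$, $\mu$ and $c$ from Theorem \ref{thm:cocycle}, and let $G$ act on $Y=Z\times\bR/\bZ$ by the skew product. By Proposition \ref{prop:transfer}, the only invariant probability measure is the product of $\mu$ with Lebesgue measure. It is essentially free and has full support. By amenability, every nonempty closed invariant set carries an invariant measure, so $Y$ is minimal.

For $s\in[0,1)$, let $c'(g,(z,s))=\lfloor s+c(g,z)\rfloor$. This is a $\bZ$-valued cocycle on $Y$. It is ergodic, since $(z,s,n)\mapsto(z,s+n)$ identifies its skew product with that of $c$. Each $c'(g,\cdot)$ is bounded and almost everywhere continuous. So Lemma \ref{lem:regularize} gives a free, minimal and uniquely ergodic Cantor $G$-space $Y'$ on which $c'$ is a continuous ergodic cocycle.

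By \cite{Dow}, the given simplex is affinely homeomorphic to $\rP(X_0)^\bZ$ for a minimal subshift $X_0\subseteq\{0,1\}^\bZ$. Let $X=Y'\times X_0$, with the action defined by $c'$. This is a free Cantor $G$-space, and $\rP(X)^G\cong\rP(X_0)^\bZ$ by Proposition \ref{prop:transfer}. Every invariant measure on $X$ is a product of measures with full support. Hence $X$ is minimal, again by amenability.
\end{proof}

\subsection{Non-amenable groups}

Now suppose that $G$ is non-amenable, and let $X$ be a $G$-space with $\rP(X)^G\neq\emptyset$. By \cite[Theorem 2]{Elek}, there is a free minimal Cantor $G$-space $S$ with an invariant measure $\beta$ such that $(S,\beta)$ is isomorphic to the Bernoulli shift $[0,1]^G$ with product Lebesgue measure. Let
\[
Y=X\times S,\qquad\cF=\{\nu\times\beta:\nu\in\rP(X)^G\}.
\]
We use the notation $N$ and $\cU$ from Section \ref{sec:stable}.

\begin{lem}\label{lem:bernoulli}
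The set $\cF$ is stable, and every bounded Borel function $f$ on $Y$ satisfies
\[
N(f)\leq\sup_{x\in X}\int_S|f(x,s)|\,d\beta(s).
\]
In particular, $\cU$ contains every bounded Borel function of $s$.
\end{lem}

\begin{proof}
Write a Reiter sequence as $m_k=\xi_k^2\,(\nu_k\times\beta)$ with $\xi_k\geq0$. Then $\|\xi_k\circ g-\xi_k\|_2^2\leq\|gm_k-m_k\|\to0$. The representation on $\rL^2(\beta)\ominus\mathbb C1$ is contained in a multiple of the regular representation. By Fell's absorption principle, so is its tensor product with $\rL^2(\nu_k)$. Since $G$ is non-amenable, the distance from $\xi_k$ to $\rL^2(\nu_k)\otimes1$ tends to zero. Hence $\|m_k-m_k'\times\beta\|\to0$ for some probability measures $m_k'$ on $X$. All of the assertions follow.
\end{proof}

\begin{lem}\label{lem:projection}
For $f\in\cU$ with $0\leq f\leq1$, there is a projection $q\in\cU$ with $\|f-q\|<2/3$.
\end{lem}

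\begin{proof}
For $\delta>0$, let $O_\delta$ be the set of real $h\in\cU$ such that $N(1_{\{|h|<\eta\}})<\delta$ for some $\eta>0$. This set is norm open. To see that it is dense, fix a real $h\in\cU$ and $r>0$, and let $\eta=\delta r/10$. Choose a real continuous $h_0$ with $N(h-h_0)<\delta\eta/2$ that depends on $s$ only through a finite clopen partition of $S$. Choose a Borel function $v:S\to[0,r]$ that is uniformly distributed on each cell of the partition. Then $v\in\cU$ and
\[
1_{\{|h+v|<\eta\}}\leq|h-h_0|/\eta+1_{\{|h_0+v|<2\eta\}}.
\]
By Lemma \ref{lem:bernoulli}, the right side has seminorm at most $\delta/2+4\eta/r<\delta$. So $h+v\in O_\delta$.

By the Baire category theorem, there is $h\in\bigcap_\delta O_\delta$ with $\|h-(f-1/2)\|<1/6$. The projection $q=1_{\{h>0\}}$ is an $N$-limit of continuous functions of $h$, so $q\in\cU$, and $\|f-q\|<2/3$.
\end{proof}

\begin{defn}
A separable invariant algebra $D$ with $\rC(S)\subseteq D\subseteq\cU$ is \emph{anchored} if every nonzero positive element of $D$ dominates $t1_V$ for some $t>0$ and some nonempty clopen set $V\subseteq S$.
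\end{defn}

Since $S$ is free and minimal, so is the spectrum of an anchored algebra. The next result allows us to enlarge an anchored algebra while preserving a linear inequality. The idea of copying every pattern onto a sparse set of markers is due to Weiss \cite{Wei}. We carry out the copying by slow convex interpolation.

\begin{lem}\label{lem:planting}
Let $D$ be anchored and let $f\in D$ be real. Let $F\subseteq G$ be a finite symmetric set containing $e$, and for an $r$-tuple $w$ of real functions let
\[
Tw=\sum_{h\in F}\sum_{i=1}^ra_{h,i}\,w_i\circ h,
\]
where the $a_{h,i}$ are fixed real numbers. Suppose that $w\in\cU^r$ is real and $\|f+Tw\|<\eps$. For every $\delta>0$ there is a real $w'\in\cU^r$ such that $\|f+Tw'\|<\eps$, $N(w_i-w_i')<\delta$ for all $i$, and $D$ together with the translates of the $w_i'$ generates an anchored algebra. If $F=\{e\}$ and the $w_i$ are projections, then the $w_i'$ can be taken to be projections.
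\end{lem}

\begin{proof}
Write $D=\rC(Z)$ and let $\pi:Z\to S$ be the factor map. Since $D$ is anchored, every nonempty open subset of $Z$ contains $\pi^{-1}(V)$ for some nonempty clopen $V\subseteq S$. Since $D$ is separable, there is an invariant Borel set $Y_0\subseteq Y$, conull for every measure in $\cF$, and an equivariant Borel map $\zeta:Y_0\to Z$ that induces the inclusion $D\subseteq\cU$ and satisfies $\pi\zeta(x,s)=s$. We may assume that $w$ maps $Y_0$ into a compact cube $Q\subseteq\bR^r$ and that $\sup_{Y_0}|f\circ\zeta+Tw|<\eps$. In the last case of the statement, we also assume that $w$ maps $Y_0$ into $\{0,1\}^r$.

For $V\subseteq S$, let $[V]=Y_0\cap(X\times V)$. For $v:Y_0\to Q$, define $\hat v:Y_0\to Z\times Q^G$ by
\[
\hat v(y)=\big(\zeta(y),(v(gy))_{g\in G}\big).
\]
List a countable basis for $Z\times Q^G$ as $O_k=O_k'\times O_k''$, $k\geq0$, where $O_k''$ depends on finitely many coordinates and each basic set appears infinitely often.

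We construct Borel maps $w^{(k)}:Y_0\to Q$ with components in $\cU$, and increasing clopen sets $W_k\subseteq S$, such that on $[W_k]$ the map $w^{(k)}$ is a locally constant function of $s$. Start with $w^{(0)}=w$ and $W_0=\emptyset$. Let $\eta_k,\delta_k>0$ be small numbers, to be specified below.

If the range of $\hat w^{(k)}$ misses $O_k$, change nothing at step $k$. Otherwise, choose $y_0$ with $\hat w^{(k)}(y_0)\in O_k$ and let $z_0=\zeta(y_0)$. Let $E\subseteq G$ be a nonempty finite set containing the coordinates on which $O_k''$ depends. Using the path distance in the locally finite graph on $G$ with edges $\{g,hg\}$, $h\in F$, let
\[
\chi(g)=\max(0,1-\eta_k\operatorname{dist}(g,E)).
\]
Then $\chi=1$ on $E$, the support $E'$ of $\chi$ is finite, and $|\chi(hg)-\chi(g)|\leq\eta_k$ for $h\in F$. If $F=\{e\}$, then $\chi=1_E$.

Choose an open neighbourhood $O\subseteq O_k'$ of $z_0$ such that for $z\in O$:
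\begin{enumerate}
\item $|f(gz)-f(gz_0)|<\eta_k$ for $g\in FE'$;
\item for $g\in E'$, $\pi(gz)\in W_k$ if and only if $\pi(gz_0)\in W_k$, and in that case $w^{(k)}$ has the same value over these two points of $S$.
\end{enumerate}
Choose a nonempty clopen $V\subseteq S$ with $\pi^{-1}(V)\subseteq O$. Since $S$ is free and $\beta$ has no atoms, we can shrink $V$ so that the sets $gV$, $g\in F^2E'$, are pairwise disjoint and $\beta(E'V)<\delta_k$. Define
\[
w^{(k+1)}(gy)=(1-\chi(g))\,w^{(k)}(gy)+\chi(g)\,w^{(k)}(gy_0),\qquad y\in[V],\ g\in F^2E',
\]
and let $w^{(k+1)}=w^{(k)}$ elsewhere. Let $W_{k+1}=W_k\cup EV$.

The new map has components in $\cU$ and differs from $w^{(k)}$ only on $[E'V]$. By (2), it agrees with $w^{(k)}$ on $[W_k]$. It is constant on $[gV]$ for $g\in E$, so the inductive hypothesis is preserved. Moreover, $\hat w^{(k+1)}$ maps $[V]$ into $O_k$. Since later steps make no change on $[EV]$, the same is true at all later steps.

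Let $b_k=f\circ\zeta+Tw^{(k)}$. Then $b_{k+1}=b_k$ outside $[FE'V]$. For $y\in[V]$ and $g\in FE'$, condition (1) and the estimate on $\chi$ give
\[
\big|b_{k+1}(gy)-(1-\chi(g))b_k(gy)-\chi(g)b_k(gy_0)\big|\leq M\eta_k,
\]
where $M=1+\operatorname{diam}(Q)\sum|a_{h,i}|$. Hence $\sup|b_{k+1}|\leq\sup|b_k|+M\eta_k$. Choose the parameters so that $\sup|b_0|+M\sum\eta_k<\eps$ and $(1+\operatorname{diam}Q)\sum\delta_k<\delta$.

By the Borel-Cantelli lemma, $w^{(k)}(y)$ is eventually constant for almost every $y$, with respect to every measure in $\cF$. Let $w'(y)$ be the eventual value where it exists, and $w(y)$ otherwise. By Lemma \ref{lem:bernoulli},
\[
N(w_i'-w_i^{(k)})\leq\operatorname{diam}(Q)\sum_{j\geq k}\delta_j.
\]
So $w_i'\in\cU$ and $N(w_i-w_i')<\delta$. Also $\|f+Tw'\|<\eps$. If $F=\{e\}$, then no new values are introduced, so projections remain projections.

A nonzero positive element of the enlarged algebra has the form $\Phi\circ\hat w'$, with $\Phi\geq0$ continuous on $Z\times Q^G$. There is a basic set $O_*$ and $t>0$ such that $\Phi\geq t$ on $O_*$ and $(\hat w')^{-1}(O_*)$ is non-null for some measure in $\cF$. For almost every $y$ in this set, $\hat w^{(k)}(y)\in O_*$ for all large $k$. So the construction above was carried out at some step with $O_k=O_*$. For the corresponding set $V$, the map $\hat w'$ sends $[V]$ into $O_*$, and hence $\Phi\circ\hat w'\geq t1_V$.
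\end{proof}

\begin{thm}\label{thm:minimal-model}
Let $G$ be a countable non-amenable group and let $X$ be a $G$-space with $\rP(X)^G\neq\emptyset$. There is a free minimal Cantor $G$-space $Z$ with $\rP(Z)^G\cong\rP(X)^G$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:planting}, an anchored algebra $D$ can be enlarged to an anchored algebra containing any one of the following.
\begin{enumerate}
\item For real $f\in D$ and $\eps>\max_\cF|\nu(f)|$, real functions $w_i$ such that $\|f+\sum_i(w_i\circ g_i-w_i)\|<\eps$ for some $g_i\in G$. Here we start from Theorem \ref{thm:coboundary}.
\item For $f\in D$ with $0\leq f\leq1$, a projection $q$ with $\|f-q\|<2/3$. Here we start from Lemma \ref{lem:projection} and take $F=\{e\}$.
\item For real $h\in\rC(X)$ and $\delta>0$, a function $h'$ with $N(h-h')<\delta$. Here we take $f=0$, $T=0$ and $w=h$.
\end{enumerate}
Construct anchored algebras $\rC(S)=D_0\subseteq D_1\subseteq\cdots$, making one such enlargement at each stage. By a diagonal enumeration, we can arrange that (1) and (2) are eventually carried out for a countable dense set of the relevant $f$ in each $D_n$, and (3) for a countable dense set of $h$, with all relevant rational $\eps$ and $\delta$. Let $\rC(Z)$ be the closure of $\bigcup D_n$.

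As an inverse limit of free minimal $G$-spaces, $Z$ is free and minimal. By (2), projections separate its points, so it is a Cantor set. By (1), $\rC(Z)$ is saturated, so by Corollary \ref{cor:saturated} the continuous affine map $\cF\to\rP(Z)^G$ is surjective. By (3), it is injective.
\end{proof}

\section{Kazhdan's property (T)}

In this section we will assemble the proofs of the theorems from the introduction, and show that they require metrizability.

\begin{proof}[Proof of Theorem \ref{thm:main-nc}]
The conditions are necessary by Theorem \ref{thm:known}(3). If $L$ is an nc Bauer simplex, then by Theorem \ref{thm:known}(2) it is realized by the trivial action on a C*-algebra, which is separable since $L$ is metrizable.

Suppose that $G$ does not have property (T) and that $L$ is an nc simplex. Theorem \ref{thm:flow} gives a flow on a separable C*-algebra $A$ with $\rK(A)^\bR\cong L$. Theorem \ref{thm:cocycle} and Proposition \ref{prop:transfer} give an action of $G$ on $\rC(Z,A)$ with $\rK(\rC(Z,A))^G\cong L$. The last assertion follows from Proposition \ref{prop:simple}.
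\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-classical}]
A nonempty set $\rP(X)^G$ is a metrizable simplex, and by \cite[Theorem 1]{GW} it is a Bauer simplex if $G$ has property (T). A metrizable Bauer simplex is realized by the trivial action on its extreme boundary.

Suppose that $G$ does not have property (T). By \cite{Dow}, any metrizable simplex is the set of invariant measures of a homeomorphism of a compact metrizable space. By Lemma \ref{lem:torus}, it is also realized by the suspension flow, say on $X$. By Theorem \ref{thm:cocycle} and Proposition \ref{prop:transfer}, it is realized by an action of $G$ on $Z\times X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-cantor}]
If $G$ is non-amenable, combine Theorem \ref{thm:main-classical} with Theorem \ref{thm:minimal-model}. If $G$ is amenable, then it does not have property (T), and the result is Proposition \ref{prop:amenable}.
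\end{proof}

Kirchberg and Wassermann \cite{KW} constructed a separable nuclear operator system that is not a C*-algebra and whose nc state space $\mathbf P$ is an nc Poulsen simplex (see \cite[Section 11]{KS}). The following immediate consequence of Theorem \ref{thm:main-nc} supplies a noncommutative counterpart of the Poulsen half of the theorem of Glasner and Weiss.

\begin{cor}
Fix a metrizable nc simplex $L$ that is not an nc Bauer simplex, for example $L=\mathbf P$. A second countable locally compact group fails to have property (T) if and only if it acts on a separable simple C*-algebra with invariant nc states affinely homeomorphic to $L$.
\end{cor}

We finish with an nc simplex that is not realized by any of our groups, even on a non-separable C*-algebra.

\begin{example}\label{ex:nonmetrizable}
Let $\omega_1$ be the first uncountable ordinal, and let $L$ be the nc state space of
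\[
\mathcal S=\{f\in\rC([0,\omega_1]):f(\omega_1)=\tfrac12(f(0)+f(1))\}.
\]
Every Radon measure on $[0,\omega_1]$ is atomic, so $\mathcal S^{**}$ is unitally completely order isomorphic to $\ell^\infty([0,\omega_1))$. Hence $L$ is an nc simplex.

Suppose that $L\cong\rK(A)^G$, and for $\alpha<\omega_1$ let $\phi_\alpha$ be the invariant state corresponding to evaluation at $\alpha$. Choose a separable invariant subalgebra $A_0\subseteq A$ on which $\phi_0\neq\phi_1$. Each element of $A$ defines an element of $\mathcal S$, and each function in $\mathcal S$ is eventually constant. So there is $\alpha<\omega_1$ such that $\phi_\alpha=\frac12(\phi_0+\phi_1)$ on $A_0$.

Evaluation at $\alpha$ is a character of $\mathcal S^{**}$, so by the Schwarz inequality every dilation of it in $L$ is a direct sum. Let $(\pi,H,\xi)$ be the GNS representation of $\phi_\alpha$, with its unitary representation of $G$. If $\eta\perp\xi$ is an invariant vector, then the compression of $\pi$ to the span of $\xi$ and $\eta$ is an invariant nc state dilating $\phi_\alpha$. Hence $\eta\perp\pi(A)\xi$, and $\eta=0$.

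Thus the only invariant vectors are the multiples of $\xi$. The same holds in the GNS representation of $\phi_\alpha|_{A_0}$, which is a subrepresentation. An invariant positive functional dominated by $\phi_\alpha|_{A_0}$ is given by an invariant vector, so $\phi_\alpha|_{A_0}$ is an extreme invariant state on $A_0$. This is a contradiction.
\end{example}

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BV} M. E. B. Bekka and A. Valette, \emph{Kazhdan's property (T) and amenable representations}, Math. Z. \textbf{212} (1993), 293--299.

\bibitem{BS} H. Brezis and W. A. Strauss, \emph{Semi-linear second-order elliptic equations in $L^1$}, J. Math. Soc. Japan \textbf{25} (1973), 565--590.

\bibitem{CC} P. Cecchi and M. I. Cortez, \emph{Invariant measures for actions of congruent monotileable amenable groups}, Groups Geom. Dyn. \textbf{13} (2019); arXiv:1709.08183.

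\bibitem{CCG} P. Cecchi Bernales, M. I. Cortez and J. G\'omez, \emph{Invariant measures of Toeplitz subshifts on non-amenable groups}, arXiv:2305.09835.

\bibitem{CW} A. Connes and B. Weiss, \emph{Property T and asymptotically invariant sequences}, Israel J. Math. \textbf{37} (1980), 209--210.

\bibitem{CP} M. I. Cortez and S. Petite, \emph{Invariant measures and orbit equivalence for generalized Toeplitz subshifts}, Groups Geom. Dyn. \textbf{8} (2014); arXiv:1106.4280.

\bibitem{DK} K. R. Davidson and M. Kennedy, \emph{Noncommutative Choquet theory}, arXiv:1905.08436.

\bibitem{Dow} T. Downarowicz, \emph{The Choquet simplex of invariant measures for minimal flows}, Israel J. Math. \textbf{74} (1991), 241--256.

\bibitem{Elek} G. Elek, \emph{Free minimal actions of countable groups with invariant probability measures}, Ergodic Theory Dynam. Systems \textbf{41} (2021); arXiv:1805.11149.

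\bibitem{FH} B. Frej and D. Huczek, \emph{Minimal models for actions of amenable groups}, Groups Geom. Dyn. \textbf{11} (2017), 567--583.

\bibitem{GW} E. Glasner and B. Weiss, \emph{Kazhdan's property T and the geometry of the collection of invariant measures}, Geom. Funct. Anal. \textbf{7} (1997), 917--935.

\bibitem{Iba} T. Ibarluc\'ia, \emph{Relative Property (T), simplices of invariant measures, and existentially closed models}, arXiv:2608.07649.

\bibitem{Isr} R. B. Israel, \emph{Convexity in the theory of lattice gases}, Princeton University Press, 1979.

\bibitem{KKM} M. Kennedy, S.-J. Kim and N. Manor, \emph{Nonunital operator systems and noncommutative convexity}, arXiv:2101.02622.

\bibitem{KS} M. Kennedy and E. Shamovich, \emph{Noncommutative Choquet simplices}, arXiv:1911.01023. Numbering refers to the 2019 preprint.

\bibitem{KW} E. Kirchberg and S. Wassermann, \emph{C*-algebras generated by operator systems}, J. Funct. Anal. \textbf{155} (1998), 324--351.

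\bibitem{Kum} A. Kumjian, \emph{On certain Cuntz-Pimsner algebras}, Pacific J. Math. \textbf{217} (2004); arXiv:math/0108194.

\bibitem{Lan} E. C. Lance, \emph{Hilbert C*-modules}, Cambridge University Press, 1995.

\bibitem{Mey} R. Meyer, \emph{On the classification of group actions on C*-algebras up to equivariant KK-equivalence}, Ann. K-Theory \textbf{6} (2021), 157--238.

\bibitem{Rad} C. Radin, \emph{Disordered ground states of classical lattice models}, Rev. Math. Phys. \textbf{3} (1991), 125--135.

\bibitem{Slu} R. Slutsky, \emph{Invariant trace simplices and relative property (T)}, arXiv:2604.24738.

\bibitem{Str} R. A. Struble, \emph{Metrics in locally compact groups}, Compositio Math. \textbf{28} (1974), 217--222.

\bibitem{Wei} B. Weiss, \emph{Minimal models for free actions}, Dynamical systems and group actions, Contemp. Math. \textbf{567}, Amer. Math. Soc., 2012, 249--264.

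\end{thebibliography}

\end{document}
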